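# Approximation schemes for range assignment problems in the plane using Voronoi diagrams

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a range assignment problem we are given $n$ points in the plane and have to choose a transmission radius for each of them, where radius $r$ costs $r^\alpha$. We show that for every fixed $\alpha\ge 2$ each of the three classical problems of this kind has a deterministic polynomial-time approximation scheme:

- **Broadcast:** a given source has to reach every point.
- **Strong Connectivity:** every point has to reach every other point.
- **Symmetric Connectivity:** the two-way links have to form a connected graph.

To our knowledge, the best previous ratios were $4.2$, $1.85$ and $3/2+\varepsilon$, respectively. In three dimensions all three problems are APX-hard. Our starting point is the technique of Marx and Pilipczuk, who split an instance along a separator of the Voronoi diagram of a hypothetical solution. We replace the guessing of the separator by a reweighting procedure, which keeps the running time polynomial.

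## 1 Introduction

Connectivity problems tend to become easier to approximate in the plane. TSP and Steiner Tree are APX-hard in general metrics, yet they have polynomial-time approximation schemes (PTASs) in the Euclidean plane [5, 25] and in planar graphs [6, 9]. These schemes cut the instance along curves and modify the solution so that it crosses each curve only a few times.

Range assignment problems, which model energy use in wireless networks, have been an exception. A *range assignment* for a set $P$ of $n$ points is a function $\rho\colon P\to\mathbb R_{\ge0}$. Its cost is $\sum_p\rho(p)^\alpha$, and its *communication digraph* has an arc $(p,q)$ whenever $|pq|\le\rho(p)$. The exponent $\alpha=2$ describes transmission in free space, and larger exponents describe stronger attenuation.

Kirousis, Kranakis, Krizanc and Pelc [21] gave a $2$-approximation for making this digraph strongly connected. Clementi, Penna and Silvestri [14] proved that the problem is NP-hard in the plane and APX-hard in three dimensions, leaving open whether the planar case has a PTAS. The broadcast problem was introduced by Wieselthier, Nguyen and Ephremides [29]. The minimum spanning tree gives a constant ratio for it [13, 27], namely $6$ [4]. The best ratios we know of are $4.2$ for broadcast [11], $1.85$ for strong connectivity [10], and $3/2+\varepsilon$ for symmetric connectivity [19], improving on $5/3+\varepsilon$ [2].

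Both standard approaches meet an obstacle. A row of closely spaced points carries a signal over a long distance almost for free, so the cost of a solution does not bound how often it crosses a straight line. Planar graph methods work for related problems in which every link is paid for separately [7]. Here, however, one transmission pays for all the links inside a disk.

**Algorithmic results.** We give approximation schemes for all three problems. In the following statements $\alpha\ge2$ and $\varepsilon>0$ are fixed, the input is a set of $n$ points in the plane, and the algorithms are deterministic.

**Theorem 1.1 (broadcast).** *In polynomial time we can find a range assignment in which a given source reaches all points, of cost at most $1+\varepsilon$ times the minimum.*

**Theorem 1.2 (strong connectivity).** *In polynomial time we can find a range assignment with a strongly connected communication digraph, of cost at most $1+\varepsilon$ times the minimum.*

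**Theorem 1.3 (symmetric connectivity).** *In polynomial time we can find a range assignment in which the pairs $pq$ with $|pq|\le\min(\rho(p),\rho(q))$ form a connected graph, of cost at most $1+\varepsilon$ times the minimum.*

No assumption is made on the spacing of the points. The degree of the polynomial grows quickly with $1/\varepsilon$, and our proofs do not cover $\alpha<2$.

**Hardness results.** All three problems are known to be NP-hard in $\mathbb R^2$ and APX-hard in $\mathbb R^3$ for every $\alpha>1$ [17]. Hence, unless P = NP, the theorems can be extended neither to exact solutions nor to higher dimensions.

**Our techniques.** Marx and Pilipczuk [24], building on geometric approximation schemes [1, 20], partition a planar graph into the Voronoi regions of the $k$ connected objects of an unknown solution. The resulting diagram has $O(k)$ branching points and thus a separator of size $O(\sqrt k)$. They straighten this separator into $O(\sqrt k)$ paths inside the regions, guess it, and recurse.

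We apply this construction at $O(\log n)$ scales, choosing the objects so that the straightened paths are cheap and disturb little of the solution. We then buy the paths and contract them. Paying for separators in order to keep boundaries of logarithmic size goes back to Arora, Grigni, Karger, Klein and Woloszyn [6]. Guessing such separators would take superpolynomial time. Instead, we build the diagrams for a weight function that stands in for the solution, and update the weights by Welzl's doubling method [28]. To limit the number of candidate transmissions, we combine the decomposition of Klein, Plotkin and Rao [22] with the sampling argument of Clarkson and Shor [12].

## 2 Planar graphs

This section explains the ideas informally in a simpler setting. Nothing in it is used in the proofs.

**Separators made of cheap paths.** Suppose that the usable links form a planar graph with a spanning tree of cost $1$. Cut the tree into $O(N)$ rooted pieces of depth $1/N$ and regard them as Voronoi regions. The diagram has $O(N)$ branching points, so $O(\sqrt N)$ paths leading to the roots form a balanced separator.

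If we repeat this until every part contains at most $q^2$ roots, we use $O(N/q)$ paths, of total cost $O(1/q)$. We then double $N$ and continue inside the parts. After $O(\log n)$ rounds we have paid $O(\log n/q)$, and contracting the paths leaves a graph of treewidth $O(q)$. For $q=\Theta(\log n/\varepsilon)$, single-exponential dynamic programming finishes the job in polynomial time.

**Adding disks.** We represent disks by auxiliary vertices and edges. At scale $w$, where $N\approx w^{-\alpha}$, we can afford about $N$ auxiliary edges longer than $w$, since they and their crossings can be made objects of the diagram. Section 3 shows that this many suffice.

Short auxiliary edges that cross a separator have to be deleted, and the solution has to be repaired if it used them. Repairing all of them would lose another factor $\log n$. The regions should therefore be small where the solution uses many such edges. This is how the hypothetical solution enters the Voronoi partition in Section 4.

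## 3 The general problem

Constants in $O(\cdot)$ may depend on $\alpha$, and subscripts indicate further dependencies. Operations on real numbers, including powers and rounding, take unit time. For a segment $e$ we write $c(e)=|e|^\alpha$, and we extend $c$ to sets of segments by summation.

### 3.1 Simplifying assumptions

The squared edge lengths of a minimum spanning tree of points in the unit square have a bounded sum [18]. As $\alpha\ge 2$, this implies:

> $(\ast)$ Any finite set of points in a disk of radius $r$ has a spanning tree of cost $O(r^\alpha)$.

Let $T$ be the minimum spanning tree of $P$, and scale so that $c(T)=1$. Making every edge of $T$ a two-way link shows that $\mathrm{OPT}\le2$ in all three problems. Applying $(\ast)$ to the disks of an optimum solution gives a connected spanning graph, so $\mathrm{OPT}=\Omega(1)$. It is therefore enough to find a solution of cost $\mathrm{OPT}+O(\varepsilon)$.

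Moving each point by at most $\varepsilon/n$ can be compensated by adding $2\varepsilon/n$ to each range, at cost $O(\varepsilon)$. So we assume that no three points are collinear, no four are cocircular, and all distances are different. We also assume that $n$ is large in terms of $\varepsilon$, as otherwise brute force applies.

The following graph will be used for all repairs. Distances in it are measured with respect to $c$.

**Lemma 3.1.** *We can compute a plane straight-line graph $H\supseteq T$ on $P$ such that:*

1. *$c(H)\le2$, and $\operatorname{dist}_H(u,v)\le3|uv|^\alpha$ for all $u,v\in P$;*
2. *every disk of radius $r$ meets $O(1)$ edges of $H$ with length in $[r,2r]$;*
3. *every edge $uv$ of $H$ is a Delaunay edge of every subset of $P$ containing $u$ and $v$.*

*Proof.* The Gabriel graph consists of the pairs $uv$ whose closed diametral disk contains no other point. It is plane, contains $T$, and satisfies (3). If $x$ lies in the diametral disk of $uv$, then $c(ux)+c(xv)\le c(uv)$. By induction, any $u,v$ are joined by a Gabriel path of cost at most $c(uv)$.

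Scan the Gabriel edges by increasing length, and add $e$ to $H$ unless its ends are already at distance at most $3c(e)$. Then $T\subseteq H$ and the distance bound holds. In a planar graph, this greedy spanner costs at most twice as much as the minimum spanning tree [3].

If (2) failed for a large constant, there would be two edges $uv$ and $u'v'$ of length at least $r$ with $|uu'|,|vv'|\le r/2$. Suppose $uv$ was scanned later. At that time all Gabriel edges of length at most $r/2$ had been scanned, so $u$ and $v$ were at distance at most $6(r/2)^\alpha+c(u'v')\le3c(uv)$. This is a contradiction. ∎

By $(\ast)$ and (1), the points of $P$ in a disk of radius $r$ lie in a connected subgraph of $H$ of cost $O(r^\alpha)$. We say that this subgraph *spans* the disk.

### 3.2 Problem definition

A *relay network with parameter $\kappa$* is a digraph $\mathcal N$ with nonnegative arc prices. Its vertices are the points of $P$ and further points of the plane, called *relays*. Its *edges* are the segments underlying its arcs. No edge passes through a vertex, and no three edges share an interior point. A *chain* is a directed path of one or more relays. Every edge $e$ has a *size* $\ell(e)\ge|e|$. We require the following.

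- **(N1)** The arcs within $P$ are the two orientations of each edge $e$ of $H$. They have price at most $2c(e)$, and $\ell(e)=|e|$.
- **(N2)** Every other edge is *owned* by a relay at one of its ends. All edges owned by a relay $a$ have the same size $\ell(a)$, and at least one of them ends in $P$. An arc $(a,b)$ between relays is owned by $a$ and satisfies $\ell(b)\le\ell(a)/2$.
- **(N3)** For every $r>0$, at most $\kappa/r^\alpha$ edges have size at least $r$, and every disk of radius $r$ meets at most $\kappa$ edges with size in $[r,2r]$.
- **(N4)** There are at most $\kappa n^3$ arcs and chains.

In the problem Relay Connectivity we are also given a source $z\in P$. A set of arcs is *feasible* if $z$ reaches all of $P$ in it. In the *two-way* version, all of $P$ must also reach $z$.

For a set $X$ of relays, let $\operatorname{vol}(X)=\sum_{a\in X}\ell(a)^\alpha$. A *weighting* $\mu$ gives the chains nonnegative weights of sum at most $1$, and $\mu[X]$ denotes the weight of the chains that meet $X$. A number $B$ is a *robust bound* if there is a weighting $\mu^*$ such that, for all sets $X_1,X_2$ of relays, $\mathcal N-(X_1\cup X_2)$ has a feasible set of price at most
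$$B+\kappa\big(\operatorname{vol}(X_1)+\mu^*[X_2]\big).$$
Intuitively, $\mu^*$ records how much a solution of price $B$ relies on each chain. The algorithm knows neither $B$ nor $\mu^*$.

**Theorem 3.2 (Main result).** *For either version of Relay Connectivity and every $\delta>0$, in time $n^{O_{\kappa,\delta}(1)}$ we can find a feasible set whose price is at most $B+\delta$ for every robust bound $B$.*

### 3.3 Applications of Theorem 3.2

The main difficulty in the reductions is the first bound of (N3). Along two cheap parallel rows of points there are many disks that jump from one row to the other. Such disks are nearly interchangeable, and the next lemma shows that few remain once duplicates are removed. Two tuples of points are *$\theta$-close* if they have the same length and corresponding entries are at distance at most $\theta$ in $H$.

**Lemma 3.3.** *Let $0<\theta\le1$ and $r^\alpha\le\beta\theta$, where $\beta\ge1$. Let $\mathcal S$ be a family of tuples, each consisting of at most $m$ points of $P$ lying in some disk of radius $r$. If no two of the tuples are $\theta$-close, then $|\mathcal S|=O_{m,\beta}(1/\theta)$.*

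*Proof.* As $H$ is planar, there is a random partition of $P$ into parts of $\operatorname{dist}_H$-diameter at most $\theta$ in which each edge $e$ of $H$ is cut with probability $O(c(e)/\theta)$ [22, 15]. Call the components of the subgraphs induced by the parts *clusters*. Counting the cut edges of $T$ shows that the expected number of clusters is $O(1/\theta)$.

Likewise, counting the cut edges of a subgraph spanning a disk of radius $r$ shows that the disk contains points of $O(\beta)$ clusters in expectation. Thus, for some integer $b=O(\beta)$ with $b\ge2$, the disk of each tuple meets at most $b$ clusters with probability at least $1/2$. Call the tuple *good* in this case. It suffices to show that, for every partition, the number of good tuples is $O_{m,b}(1)$ times the number of clusters.

Let $G$ be the graph on the clusters in which two clusters are adjacent if they meet a common *witness* disk that meets at most $b$ clusters. Take any set $U$ of clusters and sample each member independently with probability $1/b$. An edge of $G[U]$ is *exposed* if its ends are exactly the sampled clusters meeting its witness. This has probability at least $b^{-2}(1-1/b)^{b-2}\ge1/(3b^2)$.

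Consider the Delaunay graph of the points in the sampled clusters. Each sampled cluster is connected in it by Lemma 3.1(3). The points in any disk induce a connected subgraph of a Delaunay graph, so the ends of an exposed edge are joined by a Delaunay edge. Hence the exposed edges form a planar graph, and their expected number is at most $3|U|/b$. It follows that $G[U]$ has at most $9b|U|$ edges.

The clusters can therefore be ordered so that each has at most $18b$ later neighbors. The clusters of a good tuple form a clique, so they all belong to the set consisting of the earliest one and its later neighbors. This leaves at most $m(18b+1)^m$ sequences of clusters for each earliest cluster. Two tuples with the same sequence would be $\theta$-close. ∎

Let $K=\lceil1/\varepsilon\rceil\ge3$ and $s_i=K^{-i}$, and let $L$ be the first index with $s_L\le n^{-2}$. For $i=0,\dots,L$, consider nested grids of half-open squares of side $s_i$. A square containing a point of $P$ is a *cell of level $i$*. Its *children* are the cells of level $i+1$ inside it. In every cell $C$ we fix a *representative* $p_C\in P\cap C$.

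Let $\lambda(p)$ be the largest cost of an edge of $T$ at $p$, so that $\lambda(P)\le2$. A cell $C$ of level $i<L$ is *dense* if $\lambda(P\cap C)>s_{i+1}^\alpha$, and *sparse* otherwise. There are $O_\varepsilon(s_i^{-\alpha})$ dense cells of level $i$.

**Lemma 3.4.** *For a sparse cell $C$ of level $i$, some subgraph of $H$ of cost $O(\varepsilon s_i^\alpha)$ connects every point of $P\cap C$ to the representative of a child of $C$.*

*Proof.* The forest $T[P\cap C]$ costs at most $s_{i+1}^\alpha$. If $P\subseteq C$, it suffices. Otherwise each of its components is incident with an edge of $T$ leaving $C$. This edge has length at most $s_{i+1}$, so the component meets one of the $O(K)$ children within that distance of the boundary of $C$. Spanning each of these children costs $O(Ks_{i+1}^\alpha)=O(\varepsilon s_i^\alpha)$ in total. ∎

*Proof of Theorems 1.1 and 1.2.* The two problems use the same network. For Theorem 1.2 we take the two-way version with an arbitrary source.

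**Construction.** A *transmission* $\tau$ of level $i<L$ is a disk whose center $p_\tau$ represents a cell of level $i$ and whose radius is $js_i$ for a positive integer $j\le K^2+4$. Its *cells* are the cells of level $i$ contained in it. It is *sparse* if all its cells are sparse. The *tuple* of $\tau$ lists $p_\tau$ and then the representatives of the children of its cells. The tuple has at most $m=O_\varepsilon(1)$ entries.

Select all transmissions that are not sparse. For each level and radius, also select a maximal set of sparse transmissions whose tuples are pairwise not $(s_i^\alpha/m)$-close. By the bound on dense cells and Lemma 3.3, we select $O_\varepsilon(s_i^{-\alpha})$ transmissions of level $i$.

A cell of level less than $L$ is *open* if it is dense, a child of a dense cell, or a cell of a selected transmission. The relays are the selected transmissions, the open cells, and the children of open cells. The arcs are as follows.

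- Each orientation of an edge $e$ of $H$ has price $c(e)$.
- A selected transmission $\tau$ of radius $r$ owns an arc $(p_\tau,\tau)$ of price $r^\alpha$, and arcs of price $0$ to its cells.
- A relay cell $C$ owns an arc $(C,p_C)$ of price $0$. If it is open, it also owns arcs of price $0$ to its children.

Place each relay $a$ of level $i$ in general position within distance $s_i$ of $p_a$. Its size is $4s_i$ if it is a cell, and $4K^3s_i$ if it is a transmission. Conditions (N1) and (N2) are immediate.

Each level $i$ has $O_\varepsilon(s_i^{-\alpha})$ relays, of which $O_\varepsilon(1)$ lie in any grid square of that level. Each relay owns $O_\varepsilon(1)$ edges. Together with Lemma 3.1, this gives (N3) with $\kappa=O_\varepsilon(1)$. There are $O_\varepsilon(n\log n)$ relays, and a chain is determined by its ends, which gives (N4).

**Arc sets ⇒ range assignments.** Given a feasible set $F$, let $\rho(p)^\alpha$ be the largest price of an arc of $F$ leaving $p$, or $0$ if there is none. The cost of $\rho$ is at most the price of $F$. A path that leaves $P$ does so by an arc $(p_\tau,\tau)$ and first returns at a point of the disk $\tau$. Hence $\rho$ is a solution.

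**Range assignments ⇒ arc sets.** We build a feasible set from an optimum assignment. Edges of $H$ are always taken in both directions. First span every cell of level $L$ and every disk of the optimum with radius less than $Ks_{L-1}$. This costs $O_\varepsilon(n^{-3})\le\varepsilon$.

Consider another disk $D$ of the optimum, with center $p$ and radius $r\le2$. Choose $i<L$ with $Ks_i\le r<K^2s_i$. Let $\tau$ be the transmission of radius $(\lceil r/s_i\rceil+3)s_i\le(1+4\varepsilon)r$ centered at the representative of the level-$i$ cell containing $p$. Its cells cover $P\cap D$. Join $p$ to $p_\tau$ in $H$, at cost $O(s_i^\alpha)$.

If $\tau$ is selected, put $\tau'=\tau$. Otherwise let $\tau'$ be a selected transmission with the same level and radius and a close tuple, and join corresponding entries in $H$, at cost $O(s_i^\alpha)$. The relays reachable from $\tau'$ by chains form an arborescence $A_D$. Take all arcs owned by its relays.

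For each $x\in P\cap D$, descend from the cell of $\tau$ containing $x$ to the first cell $C\ni x$ that is sparse or has level $L$.

- If $C$ has level $L$, then $\tau'=\tau$ and all earlier cells are dense. So $p$ reaches $p_C$, and from there $x$.
- If $C$ is sparse, then $p$ reaches the representatives of its children. This holds because $C$ is an open cell of $A_D$ when $\tau'=\tau$, and because of the joined tuples otherwise. We add the subgraph of Lemma 3.4 for $C$.

The sparse cells used here are disjoint and lie in $\tau$. By comparing areas and using $\alpha\ge2$, their subgraphs cost $O(\varepsilon r^\alpha)$ together. Thus $p$ reaches all of $P\cap D$ at price $(1+O(\varepsilon))r^\alpha$. Summing over the disks gives a feasible set of price at most $B=\mathrm{OPT}+O(\varepsilon)$.

**Robustness.** Delete $X_1\cup X_2$. It is enough to ensure, for each $D$, that $p_{\tau'}$ still reaches $p_a$ for all $a\in A_D$. Call a deleted relay $a$ *topmost* in $A_D$ if none of its proper ancestors is deleted.

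For each topmost $a$, span the disk of radius $K^3\ell(a)$ around $p_a$, at price $O_\varepsilon(\ell(a)^\alpha)$. This disk contains $p_{a'}$ for all descendants $a'$ of $a$. It also contains a point that is still reached: $p_{\tau'}$ if $a=\tau'$, and $p_b$ for the parent $b$ of $a$ otherwise. The repair depends only on $a$, so the repairs for $X_1$ cost $O_\varepsilon(\operatorname{vol}(X_1))$.

To account for $X_2$, give $\tau'$ the weight $\ell(\tau')^\alpha$ and let every relay of $A_D$ divide its weight equally among its children. A cell has at most $K^2\le K^\alpha$ children, and $\tau'$ has at most $\pi(K^2+4)^2\le K^{3\alpha}$. Hence every $a\in A_D$ receives at least $\ell(a)^\alpha$. Assign the weight of each leaf to the chain from $\tau'$ to that leaf.

No chain contains two topmost relays. So the volume of the topmost relays in $X_2$ is at most the weight of the chains meeting $X_2$. Summed over all $D$, the weights total $O_\varepsilon(1)$. After normalizing them and enlarging $\kappa$, we see that $B$ is a robust bound. Theorem 3.2 with $\delta=\varepsilon$ completes the proof. ∎

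*Proof of Theorem 1.3.* As in [2, 19], we first break an optimum solution into components of bounded size. Root a spanning tree of its two-way links at an arbitrary source $z$. The tree has cost at most $\mathrm{OPT}$, since each edge can be charged to its lower end.

At each vertex, sort the edges to its children by decreasing length and split them into consecutive groups of $K$. The first group stays in the component of the parent edge, unless the vertex is $z$ or its depth is $t$ modulo $K$. Every other group starts a new component. Each component has at most $m=K^{K+1}$ vertices.

The *power* of a component is the sum, over its vertices, of the largest cost of an incident edge in the component. The longest edge of a later group costs at most the average of the preceding group. For the best $t$, the vertices at depth $t$ modulo $K$ contribute at most $\mathrm{OPT}/K$ to the optimum. The powers therefore sum to at most $(1+2/K)\mathrm{OPT}$.

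**Construction.** Let $\Lambda=2K^2m^2$. A *team* of level $i$ is a tuple of at most $m$ representatives of level-$i$ cells, all within distance $\Lambda s_i$ of the first, its *leader*. Its price is the optimum of Symmetric Connectivity on its members alone, rounded up to a multiple of $s_i^\alpha$. Each level has $O_\varepsilon(1)$ possible prices. For each level and price, select a maximal set of teams that are pairwise not $(s_i^\alpha/m)$-close.

Each selected team becomes a relay of size $2\Lambda s_i$, placed in general position within distance $s_i$ of its leader. It owns an arc from the leader, which carries its price, and free arcs to the other members. Each orientation of an edge $e$ of $H$ has price $2c(e)$. Conditions (N1)–(N4) follow as before. A feasible set yields a solution of no greater cost, by taking the pointwise maximum of the assignments for its edges and teams.

**A robust bound.** Consider a component whose longest edge has length $r$. If $r<Kms_L$, replace its edges by paths in $H$. This costs at most $\varepsilon$ over all such components.

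Otherwise choose $i$ with $Kms_i\le r<K^2ms_i$. The representatives of the level-$i$ cells meeting the component form a team, led by the representative for its top vertex. Ranges grow by at most $3s_i$, so the price of the team exceeds the power of the component by $O(mr^{\alpha-1}s_i)=O(\varepsilon r^\alpha)$. Join the vertices to their representatives in $H$, and join the representatives to the members of a close selected team of the same level and price. This costs another $O(\varepsilon r^\alpha)$.

We obtain a feasible set of price $\mathrm{OPT}+O(\varepsilon)$. A deleted team $a$ is repaired by spanning its members, at price $O(\ell(a)^\alpha)$. Giving each used team the weight $\ell(a)^\alpha$, of total $O_\varepsilon(1)$, shows as before that the bound is robust. We finish by applying Theorem 3.2. ∎

## 4 The main algorithm: proof of Theorem 3.2

### 4.1 Notation

Let $\Gamma$ be the plane graph obtained from the edges of $\mathcal N$ by placing a vertex at every crossing. Each edge of $\mathcal N$ becomes a path of $\Gamma$. Lengths and distances in $\Gamma$ are Euclidean path lengths. Covering a path by disks and using (N3) gives:

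> $(\ast\ast)$ A path of length at most $x$ meets at most $\kappa(1+x/r)$ edges of $\mathcal N$ with size in $[r,2r]$.

In a rooted forest, the *root path* of a vertex is the path from it to the root of its tree.

### 4.2 Voronoi partitions

Fix a weighting $\mu$, which plays the role of the solution, and a scale $0<w\le1$. An edge of $\mathcal N$ is *short* if its size is at most $w$, and *long* otherwise. A relay is *small* if its size is at most $w$.

We define weighted *traces*, which describe what is lost by cutting along $T$. Each short edge $e$ of $T$ is a trace of weight $c(e)$. Each chain has as its trace the union of the edges owned by its small relays, and this trace has the weight of the chain. The total weight is at most $2$. The small relays of a chain form a suffix with geometrically decreasing sizes. Hence any two vertices of a trace are at distance at most $4w$ in $\Gamma$.

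A *track* is a path of $\Gamma$ that runs along $T$ and contains no vertex of a long edge. It is *light* if the traces meeting it have total weight at most $w^\alpha$, and *heavy* otherwise. A *stretch* is a path of $\Gamma$ of length at most $4w$. Both may consist of a single vertex.

**Lemma 4.1.** *In polynomial time we can compute a rooted spanning forest of $\Gamma$ with $O_\kappa(w^{-\alpha})$ roots in which every root path $Q$ has the following properties.*

1. *$Q$ splits into at most two light tracks and at most three stretches.*
2. *At most one vertex of $Q$ is an end of a long edge, and at most two long edges have an interior vertex on $Q$.*

*Proof.* We first choose vertex-disjoint paths, called *objects*, and root each at one of its ends.

(a) Every end of a long edge and every crossing of two long edges is an object on its own.

(b) The other vertices on each long edge are grouped greedily into subpaths of length at most $w$.

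(c) Among the inclusion-minimal heavy tracks, we take a maximal family such that no trace meets two of its members. These tracks are disjoint, since each of their vertices lies on a trace.

(d) If no object contains a point of $P$, one such point becomes an object.

There are at most $2w^{-\alpha}$ objects of type (c). By (N3),
$$\sum_{e\text{ long}}\frac{\ell(e)}{w}\;\le\;\sum_{i\ge0}2^{i+1}\,\frac{\kappa}{(2^iw)^\alpha}\;=\;O_\kappa(w^{-\alpha}).$$
By $(\ast\ast)$, summed over $r=w,2w,4w,\dots$, a long edge $e$ crosses $O_\kappa(\ell(e)/w)$ long edges of size at most $\ell(e)$. So the numbers of objects of types (a) and (b) are also $O_\kappa(w^{-\alpha})$.

We attach the remaining vertices in three steps.

*Step 1.* Every vertex within distance $4w$ of an object is attached to the nearest object by a shortest-path forest. These are the Voronoi regions of the objects, truncated at distance $4w$.

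*Step 2.* Each component of the unattached part of the subdivided tree $T$ is attached by one edge of that tree. Paths in such a component are tracks, and we claim that they are light. A heavy one would contain a minimal heavy track. By the maximality in (c), some trace would meet both this track and an object. One of its vertices would then have been attached in Step 1.

*Step 3.* All other vertices are attached to the nearest attached vertex by a shortest-path forest. They lie on short edges, so by (N2) they are within distance $2w$ of $P$. All of $P$ is attached by the end of Step 2.

A root path thus consists of a stretch from Step 3, a light track from Step 2, a stretch from Step 1, and a part of one object, where the first three may be absent. The last part is a stretch unless the object has type (c). In that case, by minimality, it consists of the root and possibly a light track. This proves (1). All vertices of long edges lie in objects of types (a) and (b), which proves (2). ∎

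### 4.3 Voronoi separators

The next lemma is the form of the Voronoi separator of [24] that we need. For one root it is the classical separator made of three root paths [23, 26]. Friggstad and Mousavi [16] give a version with $O(N)$ paths for $N$ roots.

**Lemma 4.2.** *Given a planar graph with nonnegative vertex weights and a rooted spanning forest with $N$ roots, in polynomial time we can find $O(\sqrt N)$ root paths whose removal leaves only components of at most half the total weight.*

*Proof.* We may assume that the graph has $\nu\ge4$ vertices and, after adding edges, is a triangulation. Following [24], let the *diagram* $\mathcal D$ be its dual with the duals of the forest edges removed. It is planar and has maximum degree at most $3$. It is connected because the forest has no cycle.

The diagram has $2\nu-4$ vertices and $2\nu-6+N$ edges. Repeatedly deleting vertices of degree $1$ and suppressing vertices of degree $2$ therefore leaves at most $2N$ vertices. Planar graphs on $k$ vertices have tree decompositions of width $O(\sqrt k)$, computable in polynomial time by [23]. Hence we obtain one of width $O(\sqrt N)$ for $\mathcal D$.

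Move the weight of each vertex to an incident triangle. Some bag $W$ has the property that every component of $\mathcal D-W$ has at most half the weight. Let $S$ be the union of the root paths of the corners of the triangles in $W$.

For a component $U$ of $\mathcal D-W$, let $\partial U$ be the set of edges incident with exactly one triangle of $U$. Every vertex has even degree in $\partial U$. We claim that every $e\in\partial U$ has both ends in $S$.

If $e$ is not a forest edge, then its other triangle belongs to $W$, and the claim holds. Suppose that $e$ joins a vertex $v$ to its parent. An even number of edges of $\partial U$ leave the subtree of $v$, and $e$ is the only forest edge that leaves it. So some non-forest edge of $\partial U$ has an end in this subtree. That end is a corner of a triangle in $W$, and its root path contains $e$.

Consequently, all triangles around a vertex outside $S$ belong to a single component $U$. Adjacent vertices outside $S$ share a triangle and so have the same $U$. The weight of each remaining component is thus at most the weight of one component of $\mathcal D-W$. ∎

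### 4.4 Combining the scales

We now apply Lemma 4.2 recursively, moving to a finer forest once the current part contains few of its roots.

**Lemma 4.3.** *Let $\Phi_0,\dots,\Phi_h$ be rooted spanning forests of $\Gamma$ with root sets $A_0,\dots,A_h$, where $A_h=V(\Gamma)$. Let $q$ be at least a suitable absolute constant, and suppose that $|A_0|\le q^2$. In polynomial time we can choose $O(|A_{j+1}|/q)$ root paths of $\Phi_j$ for each $j<h$, together with a tree decomposition of $\Gamma$ in which every bag is a union of $O(q)$ single vertices and subpaths of chosen paths.*

*Proof.* A recursive call receives a nonempty set $R\subseteq V(\Gamma)$ and a family $\mathcal B$ of at most $q^2$ disjoint paths outside $R$. These paths cover all neighbors of $R$ outside $R$. We start with $R=V(\Gamma)$ and $\mathcal B=\emptyset$. The *index* of the call is the largest $j$ with $|R\cap A_j|\le q^2$.

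Let $\Gamma_R$ be the planar graph obtained from $\Gamma[R\cup\bigcup\mathcal B]$ by contracting each member of $\mathcal B$. Let every vertex of $R\setminus A_j$ keep its parent from $\Phi_j$, or the contracted path containing that parent. This gives a spanning forest of $\Gamma_R$ with at most $2q^2$ roots.

Apply Lemma 4.2 twice. The first application has unit weights on $\mathcal B$. The second has unit weights on $R\cap A_{j+1}$, or on $R$ if $j=h$. We obtain at most $\gamma q$ root paths, for an absolute constant $\gamma$. Let $S$ be their union.

The parts of these paths in $R$ are subpaths of root paths of $\Phi_j$. If $j<h$ we choose those root paths, and if $j=h$ the parts are single vertices. Removing from each part the vertices of the earlier ones partitions $S\cap R$ into at most $\gamma q$ *new paths*. The bag of the call is $(S\cap R)\cup\bigcup\mathcal B$.

For each component $C$ of $\Gamma_R-S$ that meets $R$, recurse on $C\cap R$. Its family consists of the members of $\mathcal B$ lying in $C$ or in $S$, together with the new paths. A root path contains at most one member of $\mathcal B$, so this family has size at most $|\mathcal B|/2+2\gamma q$. Hence $|\mathcal B|\le4\gamma q\le q^2$ in every call, provided $q\ge4\gamma$.

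Each step halves $|R\cap A_{j+1}|$ or $|R|$, so the recursion has polynomial size. A vertex first appears in the bag of the call that removes it, and later only through the families $\mathcal B$. Its bags are therefore connected. If $u$ is removed before its neighbor $v$, it remains covered by $\mathcal B$ until $v$ is removed. So the bags form a tree decomposition.

It remains to count the calls of index $j<h$. Each of them has $|R\cap A_{j+1}|>q^2$. Those with $2^iq^2<|R\cap A_{j+1}|\le2^{i+1}q^2$ are not ancestors of one another, so their sets $R$ are disjoint. Summing over $i\ge0$ gives at most $2|A_{j+1}|/q^2$ calls, and each chooses $O(q)$ paths. ∎

### 4.5 Separability of the problem

The decomposition of $\Gamma$ has to be turned into one of small width for the network. We do so by contracting the surroundings of the chosen paths and deleting the small relays whose edges meet them.

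**Lemma 4.4.** *Given a weighting $\mu$ and $0<\eta<1$, in polynomial time we can compute:*

1. *sets $X_1,X_2$ of relays with $\operatorname{vol}(X_1)\le\eta$ and $\mu[X_2]\le\eta$;*
2. *a partition of $P$ into classes, and a set $Z$ of segments on $P$ with $c(Z)\le\eta$, such that each class lies in one component of $Z$;*
3. *a tree decomposition of width $O_\kappa(\eta^{-1}\log n)$ of the digraph $\mathcal N'$ obtained from $\mathcal N-(X_1\cup X_2)$ by identifying each class and discarding loops.*

*Proof.* Put $w_j=2^{-j}$, and let $h\ge1$ be least with $w_{h-1}^{-\alpha}\ge|V(\Gamma)|$. By (N4), $h=O_\kappa(\log n)$. For $j<h$ let $\Phi_j$ be the forest of Lemma 4.1 at scale $w_j$, and let $\Phi_h$ have no edges. Then $|A_0|=O_\kappa(1)$, and $|A_{j+1}|=O_\kappa(w_j^{-\alpha})$ for all $j<h$.

Apply Lemma 4.3 with a parameter $q$ to be fixed below. Writing $w_Q$ for the scale of a chosen path $Q$, we have
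$$\sum_Q w_Q^\alpha=O_\kappa(h/q).\tag{1}$$

For each chosen path $Q$ we do the following, where "short" and "small" refer to the scale $w=w_Q$.

- Add to $X_1$ every small relay owning an edge that meets a stretch of $Q$. By $(\ast\ast)$, their volume is $O_\kappa\big(\sum_{i\ge0}2^i(w/2^i)^\alpha\big)=O_\kappa(w^\alpha)$.
- Add to $X_2$ every small relay owning an edge that meets a light track of $Q$. The chains through these relays have weight at most $2w^\alpha$, by lightness.
- For each edge of $T$ meeting a light track of $Q$, *mark* its diametral disk. These edges cost at most $2w^\alpha$, again by lightness.
- For each stretch of $Q$ that meets a short edge, mark a disk of radius $7w$ containing the stretch and all short edges meeting it. We can center this disk in $P$, since every vertex of a short edge is within distance $2w$ of $P$.

A stretch of $Q$ that meets no short edge is a single vertex, by the construction in Lemma 4.1.

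Let $Y$ be the union of the marked closed disks. Let $\Gamma_Y$ be the spanning subgraph of $\Gamma$ formed by the edges contained in $Y$. The classes are the nonempty intersections of $P$ with the components of $\Gamma_Y$.

For every marked disk, add to $Z$ a minimum spanning tree of the points of $P$ in the concentric disk of three times the radius. Every marked disk contains a point of $P$. If two marked disks intersect, then the smaller lies in the enlargement of the larger. Hence $Z$ connects all points of $P$ in any one component of $Y$, and in particular all points of a class.

By $(\ast)$ and (1), each of $c(Z)$, $\operatorname{vol}(X_1)$ and $\mu[X_2]$ is $O_\kappa(h/q)$. A suitable $q=O_\kappa(\eta^{-1}\log n)$ makes all three at most $\eta$.

It remains to construct the tree decomposition. Give each vertex of $\mathcal N'$ a *territory* in $\Gamma$. Initially, the territory of a class is its component of $\Gamma_Y$, and the territory of a relay is the relay itself. For each edge of $\mathcal N$ that survives in $\mathcal N'$, add its interior vertices to the territory of one of its ends.

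Territories are connected, and those of adjacent vertices are joined by an edge of $\Gamma$. So replacing each bag by the set of vertices whose territories meet it gives a tree decomposition of $\mathcal N'$. A single vertex of $\Gamma$ meets at most three territories. We show that a chosen path $Q$ meets at most eight.

- Each of its at most five stretches and light tracks lies in one component of $\Gamma_Y$.
- A relay on $Q$ lies on a stretch, and it has been deleted if it is small. By Lemma 4.1(2), at most one relay on $Q$ is not small.
- At most two long edges have an interior vertex on $Q$.

No short edge $e$ with an interior vertex on $Q$ survives. If $e$ is owned by a relay, that relay has been deleted. If $e\in H$ meets a stretch, it is contained in $Y$ and has become a loop. If $e\in H$ has an interior vertex on a track, then $e\in T$ because $H$ is plane, and again $e$ is contained in $Y$.

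The new decomposition therefore has width $O(q)$. ∎

### 4.6 The algorithm

The simplified instances are solved by the rank-based method of Bodlaender, Cygan, Kratsch and Nederlof [8]. They prove that a table of weighted partitions of a $u$-element set can be reduced to at most $2^{u-1}$ entries, spending time $2^{O(u)}$ per entry. For every partition $\pi$, the reduction preserves the least weight of an entry whose join with $\pi$ has a single block. Reducing the tables at every node of a connectivity dynamic program preserves its optimum.

**Lemma 4.5.** *Suppose we are given a digraph with nonnegative arc prices, a source $z$, a set of terminals, and a tree decomposition of width $k$. In time $2^{O(k)}$ times a polynomial, we can find a cheapest arc set in which $z$ reaches all terminals. The same holds if all terminals must also reach $z$.*

*Proof.* In the two-way version, some optimum is the union of an out-arborescence $F^+$ and an in-arborescence $F^-$. Both are rooted at $z$ and span the same set $U$, which contains the terminals.

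A pair $(F^+,F^-)$ of arc sets on $U$ has this form exactly when the following conditions hold.

- Every vertex of $U\setminus\{z\}$ has exactly one entering arc in $F^+$ and exactly one leaving arc in $F^-$, and $z$ has neither.
- Drawing $F^+$ and $F^-$ on two copies of $U$ that share only $z$ gives a connected undirected graph.

Add $z$ to every bag and run the usual dynamic program. For each vertex of a bag, it records whether the vertex is in $U$ and which of its two arcs have been chosen. When an arc is introduced, it is put into $F^+$, $F^-$, both or neither, and it is paid for at most once. For each of the $2^{O(k)}$ records we keep a reduced table of partitions of the $O(k)$ copies of bag vertices into components. For the one-way version, omit $F^-$. ∎

*Proof of Theorem 3.2.* Put $\eta=\delta/(4\kappa+12)$, assuming without loss of generality that $\delta\le 1$. Let $M$ be the number of chains. If $M=0$, a single round of the following procedure suffices. Otherwise give every chain weight $1$ and perform $t=\lceil\eta^{-1}\log_2(2M)\rceil$ rounds.

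1. Normalize a copy of the current weights to sum $1$, and apply Lemma 4.4 to this weighting.
2. Apply Lemma 4.5 to $\mathcal N'$, with the classes as terminals and the class of $z$ as the source.
3. Take the corresponding arcs of $\mathcal N$. For each segment of $Z$, add a shortest path of $H$ between its ends, in both directions. Record the resulting set.
4. Double the weight of every chain that meets $X_2$.

Return the cheapest recorded set.

Each round takes time $2^{O_\kappa(\eta^{-1}\log n)}n^{O(1)}=n^{O_{\kappa,\delta}(1)}$. The paths added in step 3 make the points of each class mutually reachable, so every recorded set is feasible. By Lemma 3.1 and (N1), these paths have price at most $12\eta$.

The total weight of the chains grows by a factor of at most $1+\eta$ per round. If a chain meets $X_2$ in $g$ rounds, then $2^g\le M(1+\eta)^t$, and so $g\le3\eta t$.

Let $B$ be a robust bound with weighting $\mu^*$. By the previous inequality, the average of $\mu^*[X_2]$ over the rounds is at most $3\eta$. Consider a round in which $\mu^*[X_2]\le3\eta$. The network $\mathcal N-(X_1\cup X_2)$ then has a feasible set of price at most $B+4\kappa\eta$. Identifying the classes does not increase the optimum. The set recorded in this round therefore has price at most $B+(4\kappa+12)\eta=B+\delta$. ∎
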